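\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{defn}[theo]{{\sc Definition}}
\theoremstyle{definition}
\newtheorem{rem}[theo]{{\it Remark}}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Codd}{C^\infty_{\mathrm{odd}}}

\title{Semiclassical Measures of Eigenfunctions on Aperiodic Two-Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the round sphere and for the hydrogen atom, every invariant probability measure of the classical flow is a semiclassical measure of eigenfunctions. The known proofs use a periodic flow and very large eigenspaces. We show that neither is necessary. There are smooth metrics on $\Sp$, arbitrarily close to the round one, for which every invariant measure is a semiclassical measure, although the closed geodesics have measure zero and no eigenvalue has multiplicity greater than two. This gives a negative answer to the question, recorded by Humbert, Privat and Tr\'elat, of whether the property forces all geodesics to be closed. The multiplicity bound is optimal. With simple spectrum, we obtain exactly the invariant measures that are symmetric under time reversal. The proof turns superpositions of Gaussian beams into exact eigenfunctions, using oscillatory deformations of the metric that preserve the geodesic flow up to conjugacy.
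\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold. A probability measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} if there are $L^2$-normalized complex eigenfunctions $\Psi_j$ of $-\Delta_g$, with eigenvalues tending to infinity, such that
\[
\langle \Op(a)\Psi_j,\Psi_j\rangle\xrightarrow{j\to\infty}\int_{S^*M}a\,d\mu\qquad\text{for all }a\in C^\infty(S^*M).
\]
Write $\mathcal Q(g)$ for the set of these measures, and $\mathcal I(g)$ for the set of probability measures invariant under the geodesic flow. Egorov's theorem gives $\mathcal Q(g)\subset\mathcal I(g)$. This article is about the case of equality,
\begin{equation}\label{eq:QI}
\mathcal Q(g)=\mathcal I(g),
\end{equation}
in which the correspondence principle is the only restriction on the limits of eigenfunctions.

Jakobson and Zelditch \cite{JZ99} proved \eqref{eq:QI} for round spheres. It also holds on compact rank-one symmetric spaces \cite{M08} and on spherical space forms \cite{AM10}. Lohr \cite{L23,L26} proved its analog for the attractive Coulomb operator and the regularized Kepler flow, by passing to the sphere with the maps of Moser and Fock.

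These examples share two features. The flow is periodic, so every invariant measure is a mixture of closed orbits. Moreover, the eigenspaces are so large that states concentrating on different orbits can be added inside one eigenspace. Periodicity alone does not imply \eqref{eq:QI}, as Maci\`a and Rivi\`ere showed on certain Zoll surfaces \cite{MR16}. Whether it is necessary is stated as an open question by Humbert, Privat and Tr\'elat \cite[\S1.4]{HPT}: does \eqref{eq:QI} imply that all geodesics are closed? We show that it does not.

\subsection{Statement of Results}

\begin{theo}\label{theo:1}
Every $C^\infty$ neighborhood of the round metric on $\Sp$ contains a smooth metric $g$ with the following properties.
\begin{enumerate}
\item[(i)] Every probability measure invariant under the geodesic flow is a semiclassical measure. That is, $\mathcal Q(g)=\mathcal I(g)$.
\item[(ii)] The periodic points of the geodesic flow have Liouville measure zero.
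\item[(iii)] Every eigenvalue of $-\Delta_g$ has multiplicity at most two.
\end{enumerate}
\end{theo}

Let $\iota(x,\xi)\coloneqq(x,-\xi)$. If the spectrum is simple, each eigenfunction is real up to a constant factor, and so every semiclassical measure is $\iota$-invariant. Hence the bound in (iii) cannot be lowered. This symmetry can be the only obstruction:

\begin{theo}\label{theo:2}
Every $C^\infty$ neighborhood of the round metric on $\Sp$ contains a smooth metric $g$ with simple spectrum, satisfying \textup{(ii)}, for which
\[
\mathcal Q(g)=\{\mu\in\mathcal I(g)\mid \iota_*\mu=\mu\}.
\]
\end{theo}

\begin{rem}
In Theorem \ref{theo:2} there is no choice of eigenbasis to be made. Nevertheless, every closed geodesic, stable or not, carries asymptotically all of the mass of some sequence of eigenfunctions, while another sequence equidistributes.
\end{rem}

The metrics are limits of metrics with integrable geodesic flow. At each stage we create finitely many elliptic closed geodesics whose convex combinations approximate all invariant measures. We then turn a superposition of Gaussian beams on them into an eigenfunction. The obstacle is the familiar difference between modes and quasimodes \cite{A72}: tunneling between the beams, however weak, decides which superpositions are eigenfunctions. We overrule it by adding to the metric a small diffraction grating at crossing points of the geodesics.

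A grating alone would destroy integrability, and with it our knowledge of the invariant measures. Its effect on the flow can be cancelled by a second grating. The main observation is that the shear of the flow lets us choose the second grating so fine that the beams do not see it. We can therefore prescribe couplings between the beams without changing the conjugacy class of the flow.

Several ingredients come from earlier work. Passing from closed orbits to all invariant measures by density is the scheme of \cite{JZ99,L23}. The variation of a parameter in Step 2 of Section \ref{sec:beams} follows an idea of Hassell \cite{H10}; see also \cite{GH22}. Double eigenvalues are preserved by transversality, as in \cite{A72,CdV88}.

We also need to realize reversible Hamiltonians as geodesic flows, and we do not claim this principle as new. It descends from Guillemin's construction of Zoll metrics \cite{G76}. The recent preprint \cite{R26} proves a local surjectivity theorem for the Poincar\'e maps of nearly round metrics; see also \cite{LLUZ}. We prove the version we need because we must control how the linearized map acts on frequencies. That proof uses the one-sided Fourier analysis in the fibers found in \cite{GK80,Han,LU}.

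\subsection{Future Work}
The construction is smooth and two-dimensional. It does not decide whether an aperiodic metric satisfying \eqref{eq:QI} can be real analytic, or can exist in higher genus or higher dimension. The corresponding question for potentials with a Coulomb singularity is also left open.

\subsection{Background: Reversible Hamiltonians and Conformal Metrics}
Let $g_0$ be the round metric. For real $u\in C^\infty(\Sp)$, put $g_u\coloneqq e^{2u}g_0$, with Laplacian $\Delta_u$ and area form $dA_u$. Let $\Sigma$ be the unit cosphere bundle of $g_0$, with its Sasaki metric, its Liouville form $\alpha$, and the generator $V$ of the rotation of the fibers. We identify all unit cosphere bundles with $\Sigma$ by scaling.

Let $\mathcal E$ and $\Codd$ be the spaces of real smooth functions on $\Sigma$ that are even and odd under $\iota$. We regard $C^\infty(\Sp)$ as a subspace of $\mathcal E$. For $f\in\mathcal E$, let $X_f$ and $\Phi_f^t$ be the Reeb field and flow of $\alpha_f\coloneqq e^f\alpha$, and let $\mathcal I(f)$ be the set of invariant probability measures. This is the flow of the Hamiltonian $e^{-f}|\xi|$. For $f=u\in C^\infty(\Sp)$ it is the geodesic flow of $g_u$, and $X_u\in\operatorname{span}(X_0,V)$.

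A contactomorphism $\kappa$ that commutes with $\iota$ and preserves the coorientation defines $f^\kappa\in\mathcal E$ by $\kappa^*\alpha_f=\alpha_{f^\kappa}$. We call $f$ and $f^\kappa$ \emph{conjugate}. Given $u$ and $\phi\in\Codd$, let $\kappa_\phi$ be the time-one map of the contact vector field $Y$ with $\alpha_u(Y)=\phi$. Then, for $k\in\mathcal E$,
\begin{equation}\label{eq:variation}
\frac{d}{dt}\Big|_{t=0}(u+tk)^{\kappa_{t\phi}}=k+X_u\phi.
\end{equation}

Fix an $\iota$-invariant distance $d$ on the probability measures on $\Sigma$ that comes from a norm and induces the weak-* topology. Fix also a positive quantization $\Op^+$ on $L^2(dA_0)$ with $\Op^+(1)=I$ (see \cite{CdV85}). A unit vector $\psi\in L^2(dA_u)$ defines the probability measure
\[
\mu_\psi(a)\coloneqq\langle\Op^+(a)e^u\psi,e^u\psi\rangle,
\]
which is uniformly continuous in $e^u\psi\in L^2(dA_0)$. Semiclassical measures are the limits of $\mu_\psi$ along eigenfunctions.

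We use the semiclassical calculus of \cite{Z12}. A family $f_h$ is \emph{tempered} if each of its $C^k$ norms is $O(h^{-C_k})$. It has \emph{frequencies at least $r$} if its semiclassical wavefront set misses $\{|\eta|<r\}$. Equivalently, $\chi(-h^2\Delta_\Sigma)f_h=O(h^\infty)$ for all $\chi\in C_c^\infty((-\infty,r^2))$.

\subsubsection{The Linear Problem}
We use Hamilton's smooth tame maps \cite{H82}. Products, compositions, inverses of diffeomorphisms and flows for bounded time are standard examples.

\begin{lem}\label{lem:linear}
For $u$ near $0$ there is a smooth tame family of linear maps $\mathsf R_u:\mathcal E\to\Codd$, vanishing on $C^\infty(\Sp)$, such that
\[
\mathsf P_uf\coloneqq f-X_u\mathsf R_uf\in C^\infty(\Sp)\qquad\text{for all }f\in\mathcal E.
\]
The transpose of $\mathsf P_u$ preserves smoothness. Moreover, there is $b_0>0$ such that, if $f_h$ is tempered with frequencies at least $r>0$, then $\mathsf P_uf_h$ is tempered with frequencies at least $b_0r$. Here $u$ may depend on $h$ within a bounded subset of $C^\infty$.
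\end{lem}

\begin{proof}
Decompose complex functions on $\Sigma$ into Fourier modes in the fiber angle $\theta$. The field $X_u$ shifts modes by $\pm1$. Let $\Pi$ project onto the even modes $m\ge2$, and let $\Pi'$ project onto the odd modes $m\ge1$. We first construct a right inverse of $\Pi X_u$.

Let $0\neq\eta\in T_p^*\Sigma$. If $\eta(X_0)=0$, then $t\mapsto\eta\big((\Phi_0^t)_*V\big)$ is a nonzero combination of $\cos t$ and $\sin t$, and so takes a negative value. Using a fine partition of unity, and partitions of $\mathbb R^3$ into narrow cones $\Gamma_j$, write
\[
I=\sum_j\mathsf A_j,\qquad \mathsf A_j=\widetilde\rho_j\,\mathbf 1_{\Gamma_j}(D)\,\rho_j
\]
in local coordinates, where $\widetilde\rho_j=1$ on $\operatorname{supp}\rho_j$. By compactness we can do this, and choose $\chi_j\in C_c^\infty(\mathbb R)$ of integral one, so that
\begin{equation}\label{eq:escape}
|\eta(X_u)|\ge|\eta|/C\qquad\text{or}\qquad\eta\big((\Phi_u^t)_*V\big)\le-|\eta|/C
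\end{equation}
on $\operatorname{supp}\widetilde\rho_j$, for all $\eta\in\Gamma_j$, $t\in\operatorname{supp}\chi_j$ and small $u$. Define
\[
\mathsf B_ua\coloneqq-\sum_j\int\chi_j(t)\int_0^t(\mathsf A_ja)\circ\Phi_u^s\,ds\,dt,\qquad
\mathsf S_ua\coloneqq\Pi\sum_j\int\chi_j(t)\,(\mathsf A_ja)\circ\Phi_u^t\,dt.
\]
Then $\Pi X_u\mathsf B_u=I-\mathsf S_u$ on the range of $\Pi$.

We claim that $\mathsf S_u$ is smoothing. Let $\beta(x)$ be a cutoff in a chart of $\Sp$. The Fourier transform of $\beta\mathsf S_ua$ at $(\xi,m)$, with $m\ge2$ even, is obtained by integrating each $\widehat{\rho_ja}(\eta)$ over $\Gamma_j$ against a constant times
\[
\iint\chi_j(t)\beta(x)\widetilde\rho_j(\Phi_u^ty)\,e^{i(\eta\cdot\Phi_u^ty-\xi\cdot x-m\theta)}\,dy\,dt,\qquad y=(x,\theta).
\]
By \eqref{eq:escape} and $m>0$, either the $t$-derivative or the $\theta$-derivative of the phase has size at least $|\eta|/C$. Its $y$-gradient has size at least $|(\xi,m)|-C|\eta|$. The full gradient is therefore bounded below by a multiple of $|\xi|+m+|\eta|$. Integrating by parts $k$ times, and interpolating the resulting products of derivatives, bounds the integral by
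\[
C_k(1+\|u\|_{C^{k+k_0}})(1+|\xi|+m+|\eta|)^{-k}
\]
with $k_0$ fixed. Thus $\mathsf S_u$ has a smooth kernel with tame bounds. By dominated convergence, it is continuous in $u$ for the $L^2$ operator norm.

Next, $\Pi X_0C^\infty$ is dense in $\Pi L^2$. Indeed, an element $w$ of the orthogonal complement satisfies $X_0w=0$. Its lowest nonzero mode would be a holomorphic differential of degree at least two \cite{GK80}, and $\Sp$ has none. Since $\mathsf S_0$ is compact, there is a finite rank operator $\mathsf F$ with smooth kernel such that $\mathsf K_u\coloneqq\mathsf S_u-\Pi X_u\mathsf F$ has norm at most $\frac12$ on $\Pi L^2$ for small $u$. Hence
\[
\mathsf T_u\coloneqq\Pi X_u(\mathsf B_u+\mathsf F)=I-\mathsf K_u
\]
is invertible. The formula $\mathsf T_u^{-1}=I+\mathsf K_u+\mathsf K_u\mathsf T_u^{-1}\mathsf K_u$ shows that the inverse is continuous and tame, and differs from $I$ by a smoothing operator. It is then smooth tame \cite[II.3.1.1]{H82}. Put
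\[
\mathsf R_uf\coloneqq2\Re\,\Pi'(\mathsf B_u+\mathsf F)\mathsf T_u^{-1}\Pi f.
\]
For any $\phi$, the function $X_u\Pi'\phi$ is the sum of $\Pi X_u\phi$ and a mode of degree zero. So $X_u\mathsf R_uf$ and $f$ agree in all modes of nonzero degree, as required.

Finally, $\mathsf P_u$ is built from Fourier multipliers, differential operators, pullbacks by $\Phi_u^t$ for bounded $t$, smoothing operators, and the projections $\Pi,\Pi'$, which commute with $\Delta_\Sigma$. Each of these has the last two properties in the statement.
\end{proof}

\subsubsection{The Realization Map}
We use Hamilton's implicit function theorem with quadratic error, in the form given by its proof through near-projections \cite[III.3.3]{H82} (see also \cite[\S5]{AMN}). Let $A(z,f)$ be a smooth tame map between tame spaces with $A(z_0,f_0)=0$. Suppose there are smooth tame families $L$ of linear maps and $B$ of bilinear maps such that
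\begin{equation}\label{eq:quad}
D_zA(z,f)L(z,f)\omega=\omega+B(z,f)\{A(z,f),\omega\}.
\end{equation}
Then near $(z_0,f_0)$ there is a smooth tame map $Z$ with $A(Z(z,f),f)=0$, and $Z(z,f)=z$ whenever $A(z,f)=0$.

\begin{prop}\label{prop:real}
There is a smooth tame map $\mathcal U$ from a neighborhood of $0$ in $\mathcal E$ to $C^\infty(\Sp)$ such that $\mathcal Uf$ is conjugate to $f$, by a map depending smoothly on $f$. For $u\in C^\infty(\Sp)$ in this neighborhood, $\mathcal Uu=u$ and the conjugacy is the identity.
\end{prop}

\begin{proof}
Take $z=(u,W)$, where $W$ is an $\iota$-invariant vector field on $\Sigma$. Let $\kappa(p)\coloneqq\exp_pW(p)$, and set $A(z,f)\coloneqq\kappa^*\alpha_f-\alpha_u$. This is an $\iota$-odd one-form. With $Y\coloneqq(d\kappa)^{-1}\dot\kappa$, which determines $\dot W$ tamely,
\[
D_zA\,(\dot u,\dot W)=\mathcal L_Y\alpha_u-\dot u\,\alpha_u+\mathcal L_YA.
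\]
Given an odd one-form $\omega$, put $\phi\coloneqq\mathsf R_u(\omega(X_u))$ and $\dot u\coloneqq-\mathsf P_u(\omega(X_u))$. The form $\omega+\dot u\,\alpha_u-d\phi$ vanishes on $X_u$, so it equals $d\alpha_u(Y',\cdot)$ for a unique $Y'\in\ker\alpha$. The choice $Y\coloneqq\phi X_u+Y'$ gives \eqref{eq:quad}, with error $\mathcal L_YA$. Define $\mathcal Uf$ and the conjugacy by evaluating $Z$ at $((\bar f,0),f)$, where $\bar f$ is the fiber average of $f$.
\end{proof}

\subsubsection{Double Eigenvalues}
Let $0=\Lambda_0(u)<\Lambda_1(u)\le\cdots$ be the eigenvalues of $-\Delta_u$. For a finite set $S$ of positive integers, let $\mathcal Z_S$ be the set of $u$ near $0$ such that
\[
\Lambda_{n-1}(u)<\Lambda_n(u)=\Lambda_{n+1}(u)<\Lambda_{n+2}(u)\qquad\text{for all }n\in S.
\]
For $u\in\mathcal Z_S$ and $n\in S$, choose a real orthonormal basis $e_n,e_n'$ of the eigenspace. Let $W_S(u)$ be the span of the $2|S|$ functions $e_n^2-e_n'^2$ and $e_ne_n'$. Set
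\[
\mathcal K_u\coloneqq C^\infty(\Sp)\cap X_u\Codd.
\]
This is the space of infinitesimal conformal deformations that preserve the flow up to conjugacy.

\begin{defn}
A function $u\in\mathcal Z_S$ is \emph{$S$-regular} if the $L^2(dA_u)$ pairings with these $2|S|$ functions are linearly independent on $\mathcal K_u$.
\end{defn}

\begin{lem}\label{lem:constraint}
Let $u_*$ be $S$-regular. Then so is every nearby $u\in\mathcal Z_S$. There is a smooth map $\mathcal U_S$ from a neighborhood of $u_*$ in $\mathcal E$ to $\mathcal Z_S$ such that $\mathcal U_Sf$ is conjugate to $f$, by a map depending smoothly on $f$. For $u\in\mathcal Z_S$ near $u_*$, we have $\mathcal U_Su=u$, the conjugacy is the identity, and
\begin{equation}\label{eq:tangent}
D\mathcal U_S(u)v=v\qquad\text{for all }v\in C^\infty(\Sp)\text{ with }v\perp W_S(u).
\end{equation}
\end{lem}

\begin{proof}
Near $u_*$, the set $\mathcal Z_S$ is the zero set of a smooth map $\mathcal D$ into $\mathbb R^{2|S|}$, which lists the traceless parts of $\Delta_u$ on the two-dimensional spectral subspaces. By first order perturbation theory, its differential at a point of $\mathcal Z_S$ consists of the above pairings, up to nonzero factors. Choose $v_k=X_{u_*}\phi_k\in\mathcal K_{u_*}$, $1\le k\le2|S|$, on which these pairings form an invertible matrix. The functions
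\begin{equation}\label{eq:vk}
v_k(u)\coloneqq\mathsf P_uX_u\phi_k\in\mathcal K_u
\end{equation}
depend continuously on $u$, and $v_k(u_*)=v_k$. This proves the first assertion.

For $\zeta\in\mathbb R^{2|S|}$, let $\kappa(\zeta)\coloneqq\kappa_{\sum\zeta_k\phi_k}$. Since $\mathcal U$ is the identity on $C^\infty(\Sp)$, formula \eqref{eq:variation} shows that $\mathcal D(\mathcal U(f^{\kappa(\zeta)}))$ has invertible $\zeta$-derivative at $(f,\zeta)=(u_*,0)$. Let $\zeta(f)$ be its zero given by the implicit function theorem, and put $\mathcal U_Sf\coloneqq\mathcal U(f^{\kappa(\zeta(f))})$. The function $\zeta$ vanishes on $\mathcal Z_S$, and its derivative there vanishes on the $v$ in \eqref{eq:tangent}. The remaining assertions follow.
\end{proof}

\section{Integrable Hamiltonians and Their Elliptic Orbits}

We need a class of flows in which elliptic orbits can be created at will and all invariant measures remain under control.

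\begin{defn}\label{def:int}
We call $f\in\mathcal E$ \emph{integrable} if there is an open, $\iota$-invariant set $\Omega\subset\Sigma$ of full measure, foliated by invariant tori, such that
\begin{enumerate}
\item[(a)] each leaf has a neighborhood in which the leaves are the orbits of a free $\mathbb T^2$-action preserving $\alpha_f$;
\item[(b)] $\iota$ maps each leaf to a different leaf;
\item[(c)] each ergodic measure carried by $\Sigma\setminus\Omega$ is a limit of ergodic measures carried by leaves.
\end{enumerate}
We call $f$ \emph{aperiodic} if, in addition, almost every point lies on a leaf where the flow has irrational slope.
\end{defn}

Both notions are invariant under conjugacy. By (a), near each leaf there are homogeneous action-angle coordinates $(\theta,I)$ in which the Hamiltonian is a function $H(I)$ of degree one. The approximating measures in (c) eventually avoid any given compact union of leaves. So (c) is unaffected by changes made inside such a set. In particular, let $\mathcal J_f$ be the space of $k\in\mathcal E$ that are constant on leaves and compactly supported in $\Omega$. Then $f+k$ is integrable for all $k\in\mathcal J_f$.

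We write $\delta_\gamma$ for the invariant probability measure on a closed orbit $\gamma$.

\begin{defn}\label{def:center}
A \emph{center} of an integrable $f$ is an elliptic closed orbit $\gamma\ne\iota\gamma$, with irrational rotation number, that has the following property. Every neighborhood of $\gamma\cup\iota\gamma$ contains the support of a function $\chi\in\mathcal E$ such that
\begin{itemize}
\item $0\le\chi\le1$, $\chi$ is constant on leaves, and $\operatorname{supp}\chi\subset\Omega\cup\gamma\cup\iota\gamma$;
\item $\chi=1$ exactly on $\gamma\cup\iota\gamma$, where its transverse Hessian is nondegenerate.
\end{itemize}
\end{defn}

For such a $\chi$, the function $f+\tau\chi$ is integrable, because leaves shrink to $\gamma$ and to $\iota\gamma$. It has $\gamma$ as a closed orbit, with period multiplied by $e^\tau$.

\begin{lem}\label{lem:centers}
Let $f$ be integrable and $r>0$. Arbitrarily close to $f$ there is an integrable $f'$ with centers $\gamma_1,\dots,\gamma_m$ such that
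\begin{itemize}
\item the $2m$ orbits $\gamma_i,\iota\gamma_i$ are distinct, and $\gamma_1,\gamma_2$ meet two prescribed nonempty open sets;
\item every measure in $\mathcal I(f')$ is within distance $r$ of some $\sum t_i\delta_{\gamma_i}$ with $t_i>0$ and $\sum t_i=1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $p\in\Omega$, and let $\mu_p$ be the ergodic measure on its orbit closure. We first create a center through $p$ whose measure is as close to $\mu_p$ as we wish. All changes are small, are made near the leaf of $p$, and are copied by $\iota$.

By changing the $2$-jet of $H(I)$ at the leaf, make the slope rational there, with nonzero twist. If the slope is already rational, we keep it. If not, the new closed orbit through $p$ equidistributes on the leaf as the change tends to zero. After an integral change of basis and a translation of the angles,
\[
H=I_1K_0(y),\qquad y=I_2/I_1,\qquad K_0(y_0)>0,\quad K_0'(y_0)=0,\quad K_0''(y_0)\ne0,
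\]
where $I_1>0$ and $p$ has coordinates $y=y_0$ and $x\coloneqq\theta_2=0$. Replace $H$ by $I_1K$, where
\[
K(x,y)\coloneqq K_0(y)+\varepsilon\operatorname{sgn}(K_0''(y_0))\,\beta(y)(1-\cos x),
\]
and $\beta$ is a cutoff of small support, equal to one near $y_0$. Then $I_1$ is conserved, $\dot x=\partial_yK$ and $\dot y=-\partial_xK$.

For small $\varepsilon>0$ this is a pendulum. Its only critical points are the extremum $(0,y_0)$ and the saddle $(\pi,y_0)$. Remove their levels from $\Omega$, and use the components of the other levels of $K$ as leaves. The Liouville--Arnold actions $I_1$ and $\frac{I_1}{2\pi}\oint y\,dx$ are homogeneous, which gives (a). Condition (b) is clear. Each removed level carries exactly one invariant probability measure. That measure is therefore the limit of the ergodic measures on leaves approaching the level, which gives (c). The orbit over $(0,y_0)$ has rotation number $\pm\sqrt{\varepsilon|K_0''(y_0)|}/K_0(y_0)$, which we make irrational. It is a center, with $\chi$ a function of $K$. Earlier centers lie outside $\Omega$ and are not affected.

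Use this operation twice to obtain $\gamma_1$ and $\gamma_2$. Next, cover the space of probability measures by finitely many open balls of radius $r/4$. Suppose that a ball contains an ergodic measure of the current flow, but no $\delta_{\gamma_i}$. By (c), it contains some $\mu_p$ with $p\in\Omega$, so we can create a new center whose measure lies in that ball. After finitely many operations, every ergodic measure is within $r/2$ of some $\delta_{\gamma_i}$. The ergodic decomposition and a small change of the weights complete the proof.
\end{proof}

\begin{lem}\label{lem:aper}
Every integrable $f$ is a limit of aperiodic ones.
\end{lem}

\begin{proof}
By separability, there is a countable, $\iota$-invariant family of leaves, locally finite in $\Omega$, that suffices for (c). Up to a null set, the rest of $\Omega$ is a disjoint union of countably many bands of leaves $\mathbb T^2\times(0,1)$, exchanged in pairs by $\iota$. Summing sufficiently small bump functions on these bands gives $k\in\mathcal E$ that is constant on leaves, vanishes to infinite order off the bands, and has $dk\ne0$ almost everywhere. Then $f+tk$ is integrable.

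In polar coordinates for the actions, write $H=|I|H_1(\vartheta)$. The frequency vector of $e^{-tk}H$ has argument $\vartheta+\arctan(H_1'/H_1-tk')$. Where $k'\ne0$, the slope is thus rational for only countably many $t$. By Fubini's theorem, $f+tk$ is aperiodic for almost every $t$.
\end{proof}

We now choose the open set of metrics in which the construction takes place. Let $c\in\Codd$ be the angular momentum about the vertical axis. It is the restriction of a linear function on each fiber, and $c^2+(Vc)^2\le1$. Put
\[
\mathcal G\coloneqq\{p\in\Sigma\mid |c(p)|\ge\tfrac1{20},\ |Vc(p)|\ge\tfrac1{20}\}.
\]
Let $\pm\eta_p\in T_p^*\Sigma$ be the unit covectors that annihilate $X_0$ and $V$.

\begin{lem}\label{lem:base}
Every neighborhood of $0$ in $C^\infty(\Sp)$ contains an integrable function with a neighborhood $\mathcal O$ on which $|u|<\frac1{10}$ and the following hold.
\begin{enumerate}
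\item[(A)] For each $p\in\mathcal G$ there is $t\in\mathbb R$ with $|(\Phi_u^t)^*\eta_p|>30/b_0$.
\item[(B)] If two points have values of $|c|$ differing by at least $\frac14$, then their orbits contain points $p,p'$ in the same fiber with $\big||c(p)|-|c(p')|\big|\ge\frac1{10}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u=0$, the orbits in (B) project to great circles crossing at an angle bounded away from $0$ and $\pi$, and $c$ is conserved. So (B) holds for all small $u$.

Let $F$ be even and zero near $0$, with $F''>0$ on $[\frac1{40},1]$. Define $f$ by $e^{-f}=1+\varepsilon F(c)$. This $f$ is integrable, with $\Omega=\{0<|c|<1\}$ and actions $|\xi|$ and $c|\xi|$. For (c), note that leaves shrink to the two equators, and that each meridian is a limit of great circles in $\Omega$ on which the flow is unchanged.

The flow on $\Omega$ is $(\theta,c)\mapsto(\theta+t\omega(c),c)$, where $\omega=(1+\varepsilon F-\varepsilon cF',\varepsilon F')$. Hence
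\[
\det(\omega,\omega')=\varepsilon F''(1+\varepsilon F).
\]
On $\frac1{40}<|c|<1$, a covector that annihilates the flow direction but not the whole leaf therefore grows linearly under the flow.

Let $u=\mathcal Uf$, with conjugacy $\kappa$. As $\varepsilon\to0$, we have $\kappa\to\mathrm{id}$ in $C^1$. For small $\varepsilon$ it follows that $\frac1{40}<|c\circ\kappa|<1$ and $V(c\circ\kappa)\ne0$ on $\mathcal G$. Since $\eta_p$ annihilates $V$, it cannot also annihilate the leaf through $p\in\mathcal G$. It does annihilate $X_u$. This proves (A) for $u$, and (A) is an open condition because $\mathcal G$ is compact.
\end{proof}

\section{From Gaussian Beams to Eigenfunctions}\label{sec:beams}

\begin{prop}\label{prop:main}
Let $u\in\mathcal O$ be integrable and $S$-regular. Let $\gamma_1,\dots,\gamma_m$ be centers such that the orbits $\gamma_i,\iota\gamma_i$ are distinct, $\gamma_1$ meets $\{|c|<\frac14\}$, and $\gamma_2$ meets $\{|c|>\frac34\}$. Let $\mu=\sum t_i\delta_{\gamma_i}$ with $t_i>0$ and $\sum t_i=1$, and let $r>0$.

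Then every neighborhood of $u$ contains an integrable $\widetilde u$ for which there is an index $n\notin S$ with the following properties.
\begin{itemize}
\item $\Lambda_n(\widetilde u)>1/r$, and $\widetilde u$ is $(S\cup\{n\})$-regular.
\item The eigenspace of $\Lambda_n(\widetilde u)$ contains a unit vector $\Psi$ with $d(\mu_\Psi,\mu)<r$.
\item Every real unit vector $e$ in this eigenspace satisfies $d\big(\mu_e,\frac12(\mu+\iota_*\mu)\big)<r$.
\end{itemize}
\end{prop}

\begin{proof}
We use two large integers $\ell$ and $J$, chosen in this order, and then let $h\to0$. Exponents denoted by $C$ do not depend on $\ell$ or $J$.

\step{1}{Matching the quasi-eigenvalues}
Choose $\chi_i$ as in Definition \ref{def:center}, with disjoint supports, and put
\[
u_\tau\coloneqq\mathcal U_S\Big(u+\sum_i\tau_i\chi_i\Big),\qquad\tau\in\mathbb R^m\text{ small}.
\]
This metric is integrable. It has an elliptic closed geodesic $\gamma_i(\tau)$ of length $L_ie^{\tau_i}$, where $L_i$ is the length of $\gamma_i$. Differentiating the conjugacy relation gives
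\begin{equation}\label{eq:wi}
w_i\coloneqq\partial_{\tau_i}u_\tau=\chi_i^\tau+X_{u_\tau}\phi_i^\tau,\qquad w_i\perp W_S(u_\tau).
\end{equation}
Here $\chi_i^\tau$ is $\chi_i$ composed with the conjugacy, and $\phi_i^\tau\in\Codd$ is smooth in $\tau$.

We recall the Gaussian beams on an elliptic closed geodesic \cite{Ra76,BB91}. For large integers $k$ there are unit vectors $\psi_{i,k}(\tau)$ and numbers $\lambda_{i,k}(\tau)$ such that
\[
\big\|(\Delta_{u_\tau}+\lambda_{i,k}^2)\psi_{i,k}\big\|_{L^2}=O(k^{-J}),\qquad\lambda_{i,k}(\tau)=\frac{2\pi k}{L_i}e^{-\tau_i}+O(1).
\]
Each beam is the pushforward, by the normal exponential map, of a function on a thin cylinder with Fermi coordinates $(s,y)$. With $\lambda=\lambda_{i,k}$, this function is a cutoff times
\[
\lambda^{1/4}e^{i\lambda(s+\Gamma(s)y^2/2)}\sum_{j\ge0}\lambda^{-j/2}a_j(s,\lambda^{1/2}y).
\]
The sum is finite, $\Im\Gamma>0$, each $a_j$ is a polynomial in its second variable, and $a_0=a_0(s)\ne0$. The construction solves finitely many ordinary differential equations along the geodesic, under finitely many nonresonance conditions. These conditions hold for small $\tau$. So everything is smooth in $\tau$, and the remainder $O(1)$ is bounded in $C^1$.

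Fix $k_i\coloneqq\lfloor L_i/(2\pi h)\rfloor$. For $\lambda\in[h^{-1},h^{-1}+1]$, the equations $\lambda_{i,k_i}(\tau)=\lambda$ read
\[
\tau_i=\log\frac{2\pi k_i}{L_i\lambda}+O_{C^1}(h).
\]
They have a solution with $\tau(\lambda)=O(h)$ and $\lambda\tau_i'(\lambda)=-1+O(h)$. Write $\psi_i$ for the corresponding beams, and set $\psi_{-i}\coloneqq\overline{\psi_i}$ and $\gamma_{-i}\coloneqq\iota\gamma_i$. For $a\in\{\pm1,\dots,\pm m\}$, the family $\psi_a$ is tempered, with exponents independent of $J$. Its wavefront set is $\gamma_a$, and $\mu_{\psi_a}\to\delta_{\gamma_a}$. In particular, the $2m$ beams are orthonormal up to $O(h^\infty)$.

\step{2}{Isolating the cluster}
Put $\sigma_n(\lambda)\coloneqq\log\big(\Lambda_n(u_{\tau(\lambda)})/\lambda^2\big)$ for $n\ge1$. We claim that for small $h$ there is $\lambda\in[h^{-1},h^{-1}+1]$ such that
\begin{equation}\label{eq:isolated}
\#\{n\mid|\sigma_n(\lambda)|\le h^4\}=2m.
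\end{equation}

Let $\varrho\coloneqq1+\lambda\partial_\lambda u_{\tau(\lambda)}$ and $q\coloneqq1-\sum\chi_i$. By \eqref{eq:wi}, $\varrho=q+X_u\phi+O(h)$ for a fixed $\phi$. Extend $q$ and $\phi$ to compactly supported symbols, of degree zero near the cosphere bundle. Taking the commutator of $\Op_h(\phi)$ with the Laplacian shows that
\begin{equation}\label{eq:speed}
\langle\varrho e,e\rangle=\langle\Op_h(q)e,e\rangle+O(h)
\end{equation}
for unit vectors $e$ with $(\lambda^{-2}\Delta_{u_{\tau(\lambda)}}+1)e=O(h^2)$. For a beam, the right side is $O(h)$, since $q$ vanishes to second order on its orbit.

Choose $\omega\in C_c^\infty((-2,2),[0,1])$ equal to one on $[-1,1]$. Let $\mathsf W$ be the function of the Laplacian with eigenvalues $\omega(h^{-4}\sigma_n)$, and let
\[
\mathcal N(\lambda)\coloneqq\sum_n\int_{h^{-4}\sigma_n(\lambda)}^\infty\omega(s)\,ds.
\]
Weyl's law gives $\mathcal N=O(h^{-2})$. The variation formula $\dot\Lambda=-2\Lambda\int\dot u\,|e|^2dA_u$ gives
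\[
\lambda\,\mathcal N'(\lambda)=2h^{-4}\Tr(\mathsf W\varrho).
\]
By the mean value theorem, we can fix $\lambda$ so that $\Tr(\mathsf W\varrho)=O(h)$.

Let $\mathcal B$ be the projection of the span of the beams to the spectral subspace $\{|\sigma_n|\le h^4\}$. The projection moves each beam by $O(h^{J-4})$. So $\dim\mathcal B=2m$, and the trace of $\varrho$ over $\mathcal B$ is $O(h)$. Write $\mathsf W=\mathbf 1_{\mathcal B}+\Theta$, where $\Theta\ge0$ vanishes on $\mathcal B$. Then $\Tr(\Theta\varrho)=O(h)$.

If \eqref{eq:isolated} fails, then $\Tr\Theta\ge1$. Some unit eigenvector $e$ of $\Theta$ with positive eigenvalue must then satisfy $\langle\varrho e,e\rangle\le O(h)$. It is orthogonal to $\mathcal B$ and has spectral support in $\{|\sigma_n|\le2h^4\}$. In view of \eqref{eq:speed}, this contradicts Lemma \ref{lem:unique}, which we prove after this argument.

From now on $u'\coloneqq u_{\tau(\lambda)}$, so that $u'=u+O(h)$ in $C^\infty$. The beams show that the $2m$ values $\sigma_n$ in \eqref{eq:isolated} are $O(h^J)$.

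\step{3}{Coupling two beams without changing the flow}
For a complex function $v$ on $\Sp$, define the $2m\times2m$ matrix
\[
\mathsf M(v)_{ab}\coloneqq\int v\,\psi_b\overline{\psi_a}\,dA_{u'}.
\]
Let $E_{ab}$ denote the matrix units. By \eqref{eq:wi},
\begin{equation}\label{eq:diag}
\mathsf M(w_i)=E_{ii}+E_{-i,-i}+o(1).
\end{equation}

Call $i\ne j$ \emph{linked} if $\gamma_i$ and $\gamma_j$ contain points in the same fiber whose values of $|c|$ differ by at least $\frac1{10}$. By (B), the indices $1$ and $2$ are linked, and every other index is linked to one of them. So the graph of links is connected.

Let $i,j$ be linked, and let $a=i$ and $b=\pm j$. We claim that there is a tempered complex odd function $\phi_{ab}$ such that
\begin{equation}\label{eq:coupling}
v_{ab}\coloneqq X_{u'}\phi_{ab}\in\mathcal K_{u'}\otimes\mathbb C,\qquad v_{ab}\perp W_S(u'),\qquad\mathsf M(v_{ab})=E_{ab}+E_{-b,-a}+O(h^\infty).
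\end{equation}

We begin with the first grating. Choose $p\in\gamma_a$ and $p'\in\gamma_b$ over a point $x_0$ with $|c(p)\pm c(p')|\ge\frac1{10}$. Near $x_0$, each beam is a finite sum of strands, one for each passage of its geodesic. Let $\psi_a^0$ and $\psi_b^0$ be the strands through $p$ and $p'$. With $\beta\ge0$ a cutoff of small support, equal to one near $x_0$, put
\[
v^0\coloneqq\frac{\beta\,\psi_a^0\,\overline{\psi_b^0}}{\int\beta\,|\psi_a^0\psi_b^0|^2\,dA_{u'}}.
\]
The strands cross transversally, so the denominator is comparable to one. The wavefront set of $v^0$ is the single point $(x_0,\zeta)$, where
\[
\zeta=e^{u(x_0)}(p-p'),\qquad|\zeta|\ge\tfrac1{10}e^{-1/10}.
\]
A pair of strands contributes more than $O(h^\infty)$ to $\mathsf M(v^0)$ only if both pass through $x_0$, with directions whose difference is $p-p'$. The only pairs of unit vectors with this difference are $(p,p')$ and $(-p',-p)$. Hence $\mathsf M(v^0)=E_{ab}+E_{-b,-a}+O(h^\infty)$.

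We now construct the second grating. As a function on $\Sigma$, $v^0$ has wavefront set given by the pullback of $\zeta$ along the fiber over $x_0$. This covector annihilates $X_u$ only at $\pm p_*$, where $p_*\coloneqq(p+p')/|p+p'|$. At $p_*$ it equals $\pm|\zeta|\eta_{p_*}$. Since $c$ is linear on the fiber,
\[
|c(p_*)|=\frac{|c(p)+c(p')|}{|p+p'|}\ge\frac1{20},\qquad|Vc(p_*)|=\frac{|c(p)-c(p')|}{|p-p'|}\ge\frac1{20}.
\]
So $p_*\in\mathcal G$. Choose $\chi\in C_c^\infty(\mathbb R)$ of integral one, supported in the times at which (A) holds for $p_*$. Choose $\rho\in C^\infty(\Sigma)$ vanishing near $-p_*$, with $\rho+\rho\circ\iota=1$. Define
\[
f\coloneqq\int\chi(t)\,(\rho v^0)\circ\Phi_{u'}^t\,dt,\qquad\phi^0\coloneqq-\int\chi(t)\int_0^t(\rho v^0)\circ\Phi_{u'}^s\,ds\,dt.
\]
Then $X_{u'}\phi^0=\rho v^0-f$. With $f^+\coloneqq f+f\circ\iota$, and since $\iota$ reverses the flow,
\begin{equation}\label{eq:two}
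v^0-\mathsf P_{u'}f^+=X_{u'}\big(\phi^0-\phi^0\circ\iota+\mathsf R_{u'}f^+\big).
\end{equation}
The left side is a function on $\Sp$, so it belongs to $\mathcal K_{u'}\otimes\mathbb C$.

By nonstationary phase in $t$, only covectors that annihilate $X_u$ contribute to the wavefront set of $f$. That set therefore consists of covectors $\pm|\zeta|(\Phi_u^t)^*\eta_{p_*}$ with $t\in\operatorname{supp}\chi$. By (A) and Lemma \ref{lem:linear}, $\mathsf P_{u'}f^+$ has frequencies at least
\[
30|\zeta|\ge3e^{-1/10}>2e^{1/10}.
\]
Every product $\psi_{b'}\overline{\psi_{a'}}$ is microlocalized in $\{|\xi|\le2e^{1/10}\}$. Hence $\mathsf M(\mathsf P_{u'}f^+)=O(h^\infty)$.

Finally, the function \eqref{eq:two} has no frequencies near zero, so its pairings with the generators of $W_S(u')$ are $O(h^\infty)$. We remove them by subtracting an $O(h^\infty)$ combination of the functions \eqref{eq:vk}. This proves \eqref{eq:coupling}.

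\step{4}{Producing a double eigenvalue}
Let $Q$ be the real symmetric $m\times m$ matrix of the form
\[
\sum_{i<j\text{ linked}}\Big|\frac{x_i}{\sqrt{t_i}}-\frac{x_j}{\sqrt{t_j}}\Big|^2.
\]
Since the graph is connected, $\ker Q$ is spanned by $(\sqrt{t_i})_i$. For $z$ in a small fixed disc in $\mathbb C$, put
\[
v_z\coloneqq\sum_iQ_{ii}w_i+\sum_{i<j\text{ linked}}2Q_{ij}\Re v_{ij}+2\Re(zv_{1,-2}).
\]
By \eqref{eq:diag} and \eqref{eq:coupling}, $\mathsf M(v_z)$ converges uniformly to
\[
\mathsf M_0(z)\coloneqq Q\oplus Q+z(E_{1,-2}+E_{2,-1})+\bar z(E_{-2,1}+E_{-1,2}).
\]

We have $v_z\perp W_S(u')$ and $v_z=k+X_{u'}\phi_z$, where $k=\sum Q_{ii}\chi_i^\tau$ and $\phi_z$ is tempered. Define
\[
\widetilde u_z\coloneqq\mathcal U_S\big((u'+h^\ell k)^{\kappa_{h^\ell\phi_z}}\big)\in\mathcal Z_S.
\]
This function is integrable, being conjugate to $u+\sum(\tau_i+h^\ell Q_{ii})\chi_i$. Fix any $s$. By \eqref{eq:variation}, \eqref{eq:tangent} and Taylor's formula, for large $\ell$ the function $\widetilde u_z$ is well defined and
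\begin{equation}\label{eq:taylor}
\|\widetilde u_z-u'-h^\ell v_z\|_{C^s}=O(h^{2\ell-C}),\qquad\|\widetilde u_z-u'\|_{C^s}=O(h^{\ell-C}),
\end{equation}
with $C$ depending on $s$. Indeed, near $u$ the first two derivatives of $\mathcal U_S$ are bounded from some $C^{s'}$ to $C^s$. In particular, we can make $\widetilde u_z$ lie in the prescribed neighborhood of $u$.

The eigenvalue equation for $\widetilde u_z$ is $-\Delta_{u'}\psi=\Lambda e^{2(\widetilde u_z-u')}\psi$. By Step 2, the cluster at $\lambda^2$ has relative width $O(h^J)$ and lies at relative distance at least $h^4/2$ from the rest of the spectrum. Take $\ell$ large and then $J\ge2\ell$. By \eqref{eq:taylor}, the perturbed spectral subspace is within $O(h^{\ell-C})$ of the span of the beams, and the second order terms in the perturbation series have relative size $O(h^{2\ell-C})=o(h^\ell)$.

Project the beams to this subspace and orthonormalize them symmetrically. The resulting basis is continuous in $z$, and complex conjugation exchanges its vectors with indices $a$ and $-a$. In this basis $-\Delta_{\widetilde u_z}$ has the matrix
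\[
\lambda^2\big(I-2h^\ell(\mathsf M_0(z)+o(1))\big),
\]
uniformly in $z$.

The kernel of $\mathsf M_0(0)$ corresponds to $\Psi^0\coloneqq\sum\sqrt{t_i}\,\psi_i$ and $\overline{\Psi^0}$. For small $z$ and $h$, it continues to an isolated two-dimensional spectral subspace. Projecting and orthonormalizing again gives a basis $\Psi,\overline\Psi$ of that subspace, continuous in $z$. The Laplacian is real, so the two diagonal entries of $\mathsf M_0(z)+o(1)$ in this basis are equal. The off-diagonal entry is
\[
2\sqrt{t_1t_2}\,z+O(|z|^2)+o(1).
\]
By Brouwer's theorem it vanishes at some $z=o(1)$. Let $\widetilde u\coloneqq\widetilde u_z$ for this $z$. We have found an eigenvalue $\Lambda_n(\widetilde u)\sim h^{-2}$ of multiplicity exactly two, with an eigenfunction $\Psi=\Psi^0+o(1)$.

The beams have disjoint wavefront sets, so $\mu_\Psi\to\mu$. The real unit eigenfunctions are $\sqrt2\,\Re(e^{i\vartheta}\Psi)$. For the same reason, their measures tend to $\frac12(\mu+\iota_*\mu)$ uniformly in $\vartheta$.

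\step{5}{Regularity}
The function $\widetilde v\coloneqq\mathsf P_{\widetilde u}X_{\widetilde u}\phi_{1,-2}$ lies in $\mathcal K_{\widetilde u}\otimes\mathbb C$. By \eqref{eq:taylor} with $s$ large, it differs from $v_{1,-2}$ by $O(h^{\ell-C})$ in the uniform norm. Therefore \eqref{eq:coupling} gives
\[
\int\widetilde v\,\overline\Psi^2dA_{\widetilde u}\to2\sqrt{t_1t_2},\qquad\int\widetilde v\,\Psi^2dA_{\widetilde u}\to0,
\]
while the pairings of $\widetilde v$ with the generators of $W_S(\widetilde u)$ tend to zero. Evaluate all $2|S|+2$ pairings on the functions $v_k(\widetilde u)$ of \eqref{eq:vk} and on $\Re\widetilde v$, $\Im\widetilde v$. Up to $o(1)$, the resulting matrix is bounded and block triangular, with uniformly invertible diagonal blocks. So $\widetilde u$ is $(S\cup\{n\})$-regular for small $h$.
\end{proof}

\begin{lem}\label{lem:unique}
In the notation of Steps 1 and 2, let $e$ be a family of unit vectors with
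\[
(\lambda^{-2}\Delta_{u_{\tau(\lambda)}}+1)e=O(h^2),\qquad\langle\Op_h(q)e,e\rangle\le O(h).
\]
Then $\sum_a|\langle e,\psi_a\rangle|^2\to1$ as $h\to0$.
\end{lem}

\begin{proof}
The function $q$ is comparable to the squared distance to $\bigcup\gamma_a$. The sharp G\aa rding inequality therefore gives
\begin{equation}\label{eq:garding}
\|\Op_h(q_1)e\|=O(h^{1/2})
\end{equation}
for every $q_1\in C_c^\infty(T^*\Sp)$ that vanishes on these orbits.

Put $\hbar\coloneqq1/\lambda$. Pull $e$ back to the Fermi cylinder of $\gamma_a(\tau)$, of length $L$, and apply small fixed cutoffs in $y$, $\hbar D_y$ and $\hbar D_s-1$. Call the result $e_a$. The cotangent lift of the normal exponential map is injective near the orbit. Together with \eqref{eq:garding}, this gives
\[
\sum_a\|e_a\|^2\to1,\qquad(\hbar^2\Delta+1)e_a=o(\hbar).
\]
Also, $\langle e,\psi_a\rangle$ equals the inner product of $e_a$ with the beam on the cylinder, up to $o(1)$. It suffices to show that, along a subsequence of any given sequence, $e_a$ is asymptotically proportional to that beam.

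Write $e_a=\hbar^{-1/4}e^{is/\hbar}w(s,Y)$ with $Y=\hbar^{-1/2}y$. By \eqref{eq:garding}, the functions $w$, $Yw$ and $D_Yw$ are bounded in $L^2$ over a period. The metric is $dy^2+G^2ds^2$, with $G=1-\frac12K_g(s)y^2+O(y^3)$ and $K_g$ the Gauss curvature. The equation becomes
\[
(2+\hbar D_s)D_sw+(D_Y^2+K_g(s)Y^2)w=o(1),
\]
where the error tends to zero in $L^2_s$ after pairing with any function in $C_c^\infty(\mathbb R_Y)$. Because of the cutoff, $2+\hbar D_s$ has a bounded inverse on the spectrum of $w$. So each such pairing of $w$ is bounded in $H^1_s$. Combined with the bounds on $Yw$ and $D_Yw$, this shows that $w$ is precompact in $L^2$ over bounded intervals of $s$.

Pass to a subsequence along which $w$ converges and $e^{-iL/\hbar}\to\varpi$. The limit satisfies
\[
2D_sw+(D_Y^2+K_g(s)Y^2)w=0,\qquad w(s+L_{|a|},\cdot)=\varpi\,w(s,\cdot).
\]
The period map of this equation is a metaplectic lift of the linearized Poincar\'e map, which is conjugate to an irrational rotation. Up to a phase, it is thus unitarily equivalent to the operator multiplying the $j$th Hermite function by $e^{ij\vartheta}$, where $\vartheta/2\pi\notin\mathbb Q$. Its eigenvalues are simple. The rescaled beam converges to a nonzero solution of the same problem, with the same $\varpi$. The two limits are therefore proportional.
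\end{proof}

\section{Proof of Theorem \ref{theo:1}}

We first show how to split unwanted multiplicities without losing integrability.

\begin{lem}\label{lem:split}
Let $u$ be aperiodic and $S$-regular, and let $e_1,\dots,e_N$ be a real orthonormal basis of an eigenspace. Then at least one of the following holds.
\begin{itemize}
\item The eigenvalue splits for some integrable elements of $\mathcal Z_S$ arbitrarily close to $u$.
\item $\sum A_{ij}e_ie_j\in W_S(u)$ for every real traceless symmetric matrix $A$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal T\coloneqq C^\infty(\Sp)\cap(\mathcal J_u+X_u\Codd)$. We claim that a smooth function $a$ orthogonal to $\mathcal T$ is zero. By Lemma \ref{lem:linear} there is $\widetilde a\in\mathcal E$ with
\[
\int_\Sigma\widetilde a\,f\,|\alpha_u\wedge d\alpha_u|=\int_{\Sp}a\,\mathsf P_uf\,dA_u\qquad\text{for all }f\in\mathcal E.
\]
Since $\mathsf P_u$ maps $\mathcal J_u+X_u\Codd$ into $\mathcal T$, we get $X_u\widetilde a=0$ and $\widetilde a\perp\mathcal J_u$. By the first property, $\widetilde a$ is constant on the irrational leaves, and hence on all leaves. By the second, it vanishes on $\Omega$, and hence everywhere. Taking $f=a$ gives $a=0$.

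Let $v=k+X_u\phi\in\mathcal T$ be orthogonal to $W_S(u)$. The curve $\mathcal U_S((u+tk)^{\kappa_{t\phi}})$ consists of integrable elements of $\mathcal Z_S$. By \eqref{eq:variation} and \eqref{eq:tangent}, its initial velocity is $v$. If the eigenvalue splits along none of these curves, first order perturbation theory shows that $\sum A_{ij}e_ie_j$ is orthogonal to every such $v$. It then differs from an element of $W_S(u)$ by a function orthogonal to all of $\mathcal T$, and that function is zero.
\end{proof}

We need one more observation. Near an $S$-regular function, the generators of $W_S(u)$ are linearly independent and vary continuously in $C^1$. So $\|\nabla a\|_\infty\le C\|a\|_\infty$ on $W_S(u)$, locally uniformly in $u$. By domain monotonicity, the nodal set of a real eigenfunction with eigenvalue $\Lambda$ is $C\Lambda^{-1/2}$-dense. Hence no nonzero element of $W_S(u)$ vanishes on that nodal set once $\Lambda$ is large, again locally uniformly in $u$.

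\step{1}{The induction scheme}
Choose $\mathcal O$ by Lemma \ref{lem:base}, inside the given neighborhood of the round metric. Choose closed balls $B_j$ of probability measures, with centers $\nu_j$ and radii $r_j\to0$, such that every probability measure on $\Sigma$ lies in infinitely many of them.

We construct increasing finite sets $S_j$, increasing integers $n_j\ge j$, integrable $S_j$-regular functions $u_j$, and neighborhoods $\mathcal V_j$ of $u_j$ in $\mathcal Z_{S_j}\cap\mathcal O$. The sets $\mathcal V_j$ will be nested and closed in $C^\infty(\Sp)$, with diameters tending to zero in a complete metric. For $j\ge1$, every $u\in\mathcal V_j$ will have the following properties.
\begin{enumerate}
\item[$(1_j)$] Either $\mathcal I(u)\cap B_j=\varnothing$, or there is a unit eigenfunction $\Psi$ with eigenvalue greater than $j$ and $d(\mu_\Psi,\nu_j)<4r_j$.
\item[$(2_j)$] No nonzero element of $W_{S_j}(u)$ vanishes on the nodal set of a real eigenfunction with eigenvalue $\Lambda_n(u)$, $n>n_j$.
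\item[$(3_j)$] $\Lambda_n(u)<\Lambda_{n+2}(u)$ for all $n\le n_j$.
\item[$(4_j)$] The points of period at most $j$ form a subset of $\Sigma$ of volume less than $1/j$.
\end{enumerate}
Start with $S_0=\varnothing$, $n_0=0$, an integrable $u_0\in\mathcal O$, and a small neighborhood $\mathcal V_0$. Then $(2_0)$ and $(3_0)$ hold trivially.

Suppose that stage $j-1$ is complete. We make finitely many perturbations of $u_{j-1}$, each small enough to stay in the relative interior of $\mathcal V_{j-1}$ and to preserve regularity and the open conditions already obtained. After each use of Lemma \ref{lem:centers} or Lemma \ref{lem:aper}, we return to a conformal metric by the map $\mathcal U_S$ for the current set $S$.

\step{2}{Adding one eigenfunction}
Apply Lemma \ref{lem:centers} with $r=r_j$ and the open sets $\{|c|<\frac15\}$ and $\{|c|>\frac45\}$. The conjugacy given by $\mathcal U_{S_{j-1}}$ is as close to the identity as we wish. We thus obtain an integrable $u$ with centers as in Proposition \ref{prop:main}, such that every invariant measure is within $2r_j$ of a positive convex combination of the $\delta_{\gamma_i}$.

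Suppose that $\mathcal I(u)\cap B_j=\varnothing$. This condition is open in $u$, because limits of invariant measures are invariant. We then put $S_j\coloneqq S_{j-1}$.

Otherwise, some positive convex combination $\mu$ satisfies $d(\mu,\nu_j)\le3r_j$. Apply Proposition \ref{prop:main} with $r<\min(r_j,1/j)$, and put $S_j\coloneqq S_{j-1}\cup\{n\}$. The new double eigenspace varies continuously on $\mathcal Z_{S_j}$.

In both cases $(1_j)$ holds on a relative neighborhood of the current function. After shrinking that neighborhood, the observation on nodal sets gives $n_j\ge\max(j,n_{j-1})$ for which $(2_j)$ holds there as well.

\step{3}{Removing triple eigenvalues and periodic points}
Make the current function aperiodic by Lemma \ref{lem:aper}. Suppose that $\Lambda_n=\Lambda_{n+2}$ for some $n\le n_j$. By $(3_{j-1})$, we have $n>n_{j-1}$. We claim that the first alternative of Lemma \ref{lem:split} holds with $S=S_j$.

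If not, take three orthonormal real eigenfunctions. The map $A\mapsto\sum A_{ik}e_ie_k$ sends the five-dimensional space of traceless symmetric $3\times3$ matrices into $W_{S_j}$. Since $W_{S_{j-1}}$ has codimension at most two in $W_{S_j}$, a subspace of dimension at least three is sent into $W_{S_{j-1}}$. The determinant is an odd function, so this subspace contains a nonzero singular matrix. Its eigenvalues are of the form $s,-s,0$. Hence $W_{S_{j-1}}$ contains a product $ee'$ of two nonzero real eigenfunctions with eigenvalue $\Lambda_n$. This product is nonzero by unique continuation, and it vanishes on the nodal set of $e$. That contradicts $(2_{j-1})$.

So we can split the eigenvalue. Strict inequalities between eigenvalues are stable, and only finitely many eigenvalues are involved. Repeating the argument finitely often therefore gives $(3_j)$.

Apply Lemma \ref{lem:aper} once more, and call the result $u_j$. Its points of period at most $j$ form a compact null set. Periods are bounded below, so for nearby metrics the corresponding set lies in any prescribed neighborhood of this one. Hence $(4_j)$ holds near $u_j$. A sufficiently small closed relative neighborhood $\mathcal V_j$ completes the stage.

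\step{4}{Passing to the limit}
The sets $\mathcal V_j$ have a common point $u\in C^\infty(\Sp)$. Let $g\coloneqq g_u$. The properties $(4_j)$ and $(3_j)$ give (ii) and (iii). If $\mu\in\mathcal I(g)$, then $\mu\in B_j$ for infinitely many $j$. For each such $j$, property $(1_j)$ gives an eigenfunction $\Psi_j$ with eigenvalue greater than $j$ and $d(\mu_{\Psi_j},\mu)<5r_j$. Therefore $\mu\in\mathcal Q(g)$, which proves (i). \qed

\section{Proof of Theorem \ref{theo:2}}

We repeat the induction with $S_j=\varnothing$ for all $j$, and make two changes.

First, replace $(1_j)$ by the following condition: either $B_j$ contains no $\iota$-invariant element of $\mathcal I(u)$, or there is a real unit eigenfunction $e$ with eigenvalue greater than $j$ and $d(\mu_e,\nu_j)<4r_j$. The first alternative is again open. If $\mu$ is within $2r_j$ of an $\iota$-invariant measure, then so is $\frac12(\mu+\iota_*\mu)$. So when the first alternative fails, Proposition \ref{prop:main} gives a double eigenvalue all of whose real unit eigenfunctions satisfy the second. Real unit eigenfunctions that arise from it under a small perturbation are close to this eigenspace. The second alternative thus holds on a full neighborhood in $C^\infty(\Sp)$, and no constraint has to be kept.

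Second, replace $(3_j)$ by the condition that $\Lambda_n<\Lambda_{n+1}$ for all $n\le j$. Since $W_\varnothing=\{0\}$ and a product of two nonzero eigenfunctions is nonzero, Lemma \ref{lem:split} splits every multiple eigenvalue.

The limit metric has simple spectrum and satisfies (ii). As before, every $\iota$-invariant element of $\mathcal I(g)$ lies in $\mathcal Q(g)$. The reverse inclusion holds because the eigenfunctions are real up to constant factors. \qed

\begin{thebibliography}{CdV88}

\bibitem[AMN]{AMN} L. Ambrozio, F. C. Marques and A. Neves, \emph{Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces}, arXiv:2112.01448.

\bibitem[A72]{A72} V. I. Arnold, \emph{Modes and quasimodes}, Funct. Anal. Appl. 6 (1972), 94--101.

\bibitem[AM10]{AM10} D. Azagra and F. Maci\`a, \emph{Concentration of symmetric eigenfunctions}, Nonlinear Anal. 73 (2010), 683--688.

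\bibitem[BB91]{BB91} V. M. Babi\v c and V. S. Buldyrev, \emph{Short-Wavelength Diffraction Theory}, Springer, 1991.

\bibitem[CdV85]{CdV85} Y. Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. 102 (1985), 497--502.

\bibitem[CdV88]{CdV88} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. 63 (1988), 184--193.

\bibitem[GH22]{GH22} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022), 1769--1790.

\bibitem[G76]{G76} V. Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. 22 (1976), 85--119.

\bibitem[GK80]{GK80} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem[Ham82]{H82} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

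\bibitem[Han]{Han} X. Han, \emph{Invariant measures with uniform projection on surfaces and billiards}, arXiv:2611.18817.

\bibitem[Has10]{H10} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010), 605--618.

\bibitem[HPT]{HPT} E. Humbert, Y. Privat and E. Tr\'elat, \emph{Geometric and spectral characterization of Zoll manifolds, invariant measures and quantum limits}, arXiv:1811.12717.

\bibitem[JZ99]{JZ99} D. Jakobson and S. Zelditch, \emph{Classical limits of eigenfunctions for some completely integrable systems}, in Emerging Applications of Number Theory, IMA Vol. Math. Appl. 109, Springer, 1999, 329--354.

\bibitem[LLUZ]{LLUZ} F. Liu, X. Liu, R. Ures and Y. Zhang, \emph{Positive Liouville entropy near the round two-sphere}, arXiv:2612.10547.

\bibitem[LU]{LU} X. Liu and R. Ures, \emph{A smooth closing lemma for geodesic flows on closed surfaces}, arXiv:2612.39613.

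\bibitem[L23]{L23} N. Lohr, \emph{Semiclassical measures of eigenfunctions of the attractive Coulomb operator}, arXiv preprint, March 2023.

\bibitem[L26]{L26} N. Lohr, \emph{Semiclassical measures through Coulomb collisions}, arXiv:2607.14313.

\bibitem[M08]{M08} F. Maci\`a, \emph{Some remarks on quantum limits on Zoll manifolds}, Comm. Partial Differential Equations 33 (2008), 1137--1146.

\bibitem[MR16]{MR16} F. Maci\`a and G. Rivi\`ere, \emph{Concentration and non-concentration for the Schr\"odinger evolution on Zoll manifolds}, Comm. Math. Phys. 345 (2016), 1019--1054.

\bibitem[Ra76]{Ra76} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976), 219--242.

\bibitem[Ri26]{R26} \emph{On the richness of dynamics of geodesic flows on nearly round spheres}, preprint, arXiv:2612.33427.

\bibitem[Z12]{Z12} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

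\end{thebibliography}

\end{document}
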